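# Tkachenko Waves and the Nonlinear Elasticity of the Vortex Lattice in Rapidly Rotating Bose-Einstein Condensates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the motion of the vortex lattice of a rapidly rotating condensate, described by the two-dimensional Gross-Pitaevskii equation in a periodic cell. The cell contains $N$ vortices of core size $\varepsilon$, with $1\ll N\le\varepsilon^{-\alpha}$ for a small absolute constant $\alpha>0$. We prove that, over times of the order of $\sqrt N$ rotation periods, a macroscopically deformed triangular lattice obeys the equations of incompressible nonlinear elastodynamics. The stored energy is expressed through the Dedekind eta function. At small amplitude we obtain the shear waves predicted by Tkachenko in 1966, with the predicted speed. The same limit is established for point vortices.

## 1 Introduction

A rapidly rotating Bose-Einstein condensate imitates rigid rotation by means of a triangular lattice of quantized vortices. Tkachenko [1] predicted that this lattice resists shear and carries slow transverse waves, with speed $\frac12\sqrt{\hbar\Omega/m}$ at angular velocity $\Omega$. Baym and Chandler [2] developed a macroscopic theory in which the Euler equation acquires an elastic stress (see the review [3]), and the waves were observed in a condensate in [4]. To our knowledge, neither the waves nor the stress have been derived rigorously from the Gross-Pitaevskii (GP) equation. Such a derivation is the purpose of this paper.

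The statics of vortex lattices is by now well developed. Correggi, Rindler-Daller and Yngvason [5] found the leading energy of a rapidly rotating condensate in a flat trap. Sandier and Serfaty [6] identified the lower order energy that distinguishes one lattice from another. The optimality of the triangular lattice is the subject of the recent works [7, 8], which we shall not need.

Much less is known about dynamics. A fixed number of GP vortices follows the point vortex law [9, 10, 11]. For $N\to\infty$ the Euler equation was derived by Jerrard and Spirn [12] when $N\lesssim(\log|\log\varepsilon|)^{1/2}$, and by Serfaty [13] when $|\log\varepsilon|\ll N\ll1/\varepsilon$; see also [14]. These theorems concern times of order $1/N$, that is, a bounded number of rotation periods. Their limit equation does not see how the vortices are arranged, and it leaves a sheared lattice of uniform density at rest. In the lowest Landau level the linearized stability of the lattice was proved in [15].

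We reach times that are longer by a factor $\sqrt N$. On this scale the Euler equation fails, and the arrangement of the vortices determines the macroscopic motion. Our result is nonlinear and allows strains of order one, as long as the strained lattice remains stable.

The starting point is the key construction of [5]. There the energy is put in magnetic form, the vector potential is cancelled by a lattice of unit vortices, and the remainder is treated as the electrostatic energy of point charges in a neutralizing background. Here we deform that lattice by a time-dependent diffeomorphism and keep the first nonvanishing error made by replacing the charges with a continuum. This error is the elastic force.

Several other ingredients are borrowed. We use Ewald's splitting of the Coulomb kernel, and Strang's device [16] of combining linear stability with a very accurate approximate solution. The closest uses of consistency and stability that we know are the convergence proof for the point vortex method on Euler time scales [17] and the dynamical Cauchy-Born rule for short-range forces [18, 19]. The removal of sound waves by averaging over short time intervals follows Jerrard and Spirn [11].

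The model is as follows. Let $\Lambda$ be the triangular lattice with cell area one, $\mathbb T=\mathbb R^2/\Lambda$ and $x^\perp=(-x_2,x_1)$. For an integer $n$ put

$$h=1/n,\qquad N=n^2,\qquad \Omega=\pi N,\qquad A(x)=\Omega x^\perp .$$

We work in the rotating frame, with the centrifugal potential compensated by the trap and $\hbar=m=1$. In terms of $\tau=nt$, where $t$ is the physical time, the GP equation reads

$$in\,\partial_\tau\Psi=-\tfrac12(\nabla-iA)^2\Psi+\frac{|\Psi|^2-1}{2\varepsilon^2}\Psi .\tag{1.1}$$

We impose $\Psi(x+\ell)=c_\ell e^{i\Omega\ell^\perp\cdot x}\Psi(x)$ for $\ell\in\Lambda$, with constant phases $c_\ell$. Data in $H^2$ give global solutions, by the argument of [20]. The conserved energy, the current and the vorticity are

$$E(\Psi)=\int_{\mathbb T}\tfrac12|(\nabla-iA)\Psi|^2+\frac{(1-|\Psi|^2)^2}{4\varepsilon^2},\qquad j=\operatorname{Im}\bar\Psi(\nabla-iA)\Psi,\qquad\omega=\operatorname{curl}j+2\pi N .$$

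For a lattice $\Gamma$ with cell area one, let $\Gamma^\circ=\{p:\ p\cdot m\in2\pi\mathbb Z\text{ for all }m\in\Gamma\}$. Let $G_\Gamma$ be the periodic solution with mean zero of $-\Delta G_\Gamma=2\pi(\sum_{m\in\Gamma}\delta_m-1)$. We write $R_\Gamma=G_\Gamma+\log|x|$ and $G=G_\Lambda$.

A *configuration* is a family $a=(a_y)_{y\in h\Lambda}$ with $a_{y+\ell}=a_y+\ell$ for $\ell\in\Lambda$. Sums over $y$ run over the $N$ classes modulo $\Lambda$. The current, the vortex velocities and the energy of $a$ are

$$w_a=-\sum_y\nabla^\perp G(\cdot-a_y),\qquad V_y(a)=-h\sum_{y'\ne y}\nabla^\perp G(a_y-a_{y'}),\tag{1.2}$$

$$H_\varepsilon(a)=N\big(\pi|\log\varepsilon|+\gamma+\pi R_\Lambda(0)\big)+\pi\sum_{y\neq y'}G(a_y-a_{y'}),\tag{1.3}$$

where $\gamma$ is the core constant of Bethuel, Brezis and Hélein [21].

Section 2 contains the results: the stability of the lattice (2.1), the limit of point vortices (2.2) and the limit of the GP equation (2.3). The main proofs are in Section 3, and Section 4 lists what remains open.

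## 2 Main Results

### 2.1 Stability of the Triangular Lattice

The phonon matrix of a lattice $\Gamma$ is given by the $L^2$ Fourier series

$$D_\Gamma(q)=\nabla^2R_\Gamma(0)+\sum_{m\in\Gamma\setminus0}e^{iq\cdot m}\,\nabla^2\log|m| .\tag{2.1}$$

We call $\Gamma$ *stable* if $D_\Gamma(q)\ge c\operatorname{dist}(q,\Gamma^\circ)^2$ for some $c>0$ and almost all $q$. The following fact, and the formula on which it rests, go back to Tkachenko [1]. We include a proof with the quantitative bound we need.

**Proposition 2.1 (Stability).** *The triangular lattice is stable, and so is every sufficiently close lattice.*

*Proof.* That stability is an open condition is shown in Lemma 3.1. For $\Gamma=\Lambda$, symmetry and $\Delta R_\Lambda=2\pi$ give $\nabla^2R_\Lambda(0)=\pi I$. In complex notation the eigenvalues of $D_\Lambda(q)$ are therefore $\pi\pm|S|$, where $S=\sum_{m\ne0}e^{iq\cdot m}m^{-2}$.

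Put $q=2\pi i\kappa$ with $\kappa\in\mathbb C/\Lambda$. Then $e^{iq\cdot m}=e^{\pi(\bar\kappa m-\kappa\bar m)}$, so $\bar\partial^2S=\pi^2(\delta_0-1)$. Let $\zeta$ and $\wp$ be the Weierstrass functions of $\Lambda$. The function $Z=\zeta(\kappa)-\pi\bar\kappa$ is periodic, and $\bar\partial Z=\pi(\delta_0-1)$. The function $\frac12(\wp-Z^2)$ is bounded, its $\bar\partial$-derivative is $\pi Z$, and its mean vanishes by sixfold symmetry. Hence $S=\frac12(\wp-Z^2)$.

Let $d_0^2=2/\sqrt3$ be the minimal squared length in $\Lambda$. Take $\kappa$ in the Voronoi cell, so that $x=|\kappa|^2\le d_0^2/3$. With $e_l=\sum_{m\neq0}m^{-6l}$ put

$$P=\sum_{l\ge1}e_l\kappa^{6l},\qquad P_1=\sum_{l\geq1}(6l-1)e_l\kappa^{6l}.$$

The Laurent series $\zeta=(1-P)/\kappa$ and $\wp=(1+P_1)/\kappa^2$ give

$$2\kappa^2S=2\pi x-\pi^2x^2+\big[P_1+2(1-\pi x)P-P^2\big].$$

Let $u=x^3/d_0^6\le1/27$. The Epstein sum $\sigma=\sum_{m\ne0}(d_0/|m|)^6=6.375\ldots$ is less than $6.38$, and

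$$|P|\le\frac{\sigma u}{1-u},\qquad|P_1|\le\frac{\sigma u(5+u)}{(1-u)^2}.$$

So the bracket is at most $\sigma u\,(5.69+2.08|1-\pi x|)$ in modulus. After division by $x^2$ this bound is increasing in $x$. At $x=d_0^2/3$ it is at most $\frac{6.38}{4}(5.69+2.08\cdot0.21)<9.8$. Thus $|S|\le\pi-\frac12(\pi^2-9.8)x\le\pi-0.03|\kappa|^2$. ∎

### 2.2 The Point Vortex Regime

For $\det F=1$ define the stored energy

$$\mathcal W(F)=\pi R_{F\Lambda}(0)=-\pi\log\big(2\pi\sqrt{\operatorname{Im}z}\,|\eta(z)|^2\big).\tag{2.2}$$

Here $z$ is the modulus of the lattice $F\Lambda$ and $\eta$ is Dedekind's function. The second equality is Kronecker's limit formula. The equations of incompressible elastodynamics are

$$\partial_\tau^2X=\operatorname{div}_y\partial_F\mathcal W(\nabla X)-(\nabla p)\circ X,\qquad\det\nabla X=1,\tag{2.3}$$

where $X(\tau,\cdot)$ is a diffeomorphism and $X(\tau,y)-y$ is periodic. Changing the extension of $\mathcal W$ away from $\det F=1$ only changes the pressure $p$. We denote the velocity by $v=\partial_\tau X\circ X^{-1}$.

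We call a smooth solution on $[0,T]$ *admissible* if $\int_{\mathbb T}v=0$ and all the lattices $\nabla X(\tau,y)\Lambda$ are stable. By Proposition 2.1 the second condition holds whenever the strain is below an absolute threshold. Local existence for equations of this type is classical [22, 23], and we take an admissible solution as given. Constants $C,c>0$ may depend on it and on $T$, but not on $n$ or $\varepsilon$.

The initial configuration is

$$a^0_y=X(0,y)+\frac h{2\pi}\,\partial_\tau X(0,y)^\perp .\tag{2.4}$$

The second term creates the small excess of vortex density that carries the initial velocity.

**Theorem 2.1 (Elastic Limit of Point Vortices).** *Let $X$ be admissible and $n$ sufficiently large. The solution of $\dot a=V(a)$, $a(0)=a^0$, exists on $[0,T]$. For all $y,y'$, the deviation $r_y(\tau)=a_y(\tau)-X(\tau,y)$ satisfies*

$$|r_y|\le Ch,\qquad|r_y-r_{y'}|\le Ch|y-y'|,\qquad|\dot r_y|\le Ch .\tag{2.5}$$

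The second bound says that the vortices form locally the lattice $h\nabla X\Lambda$, with no defects.

### 2.3 The Regime $1\ll N\le\varepsilon^{-\alpha}$

**Theorem 2.2 (Elastic Limit of the GP Equation).** *There is an absolute constant $\alpha>0$ with the following property. Let $X$ be admissible, $n$ sufficiently large and $N\le\varepsilon^{-\alpha}$. Let $\Psi$ solve (1.1) with $H^2$ data satisfying*

$$\|j(0)-w_{a^0}\|_{L^1}\le\varepsilon^{1/4},\qquad E(\Psi(0))\le H_\varepsilon(a^0)+\varepsilon^{1/4}.\tag{2.6}$$

*Then for every $\tau\in[0,T]$ there is a configuration $\tilde a(\tau)$ such that*

$$\|j(\tau)-w_{\tilde a(\tau)}\|_{L^1}\le\varepsilon^{1/40},\qquad\max_y|\tilde a_y(\tau)-a_y(\tau)|\le Ch^6,$$

*where $a$ is the solution in Theorem 2.1. In particular $\tilde a$ obeys the first two bounds in (2.5). Moreover, for every smooth periodic field $Y$,*

$$\Big|\int_{\mathbb T}Y\cdot(hj-v)\Big|\le C_Yh .$$

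*Data satisfying (2.6) exist, for suitable phases $c_\ell$.*

**Corollary 2.1 (Tkachenko Waves).** *Fix $T>0$ and $k\in\Lambda^\circ\setminus0$, and put $\hat k=k/|k|$. For small $s$, let $a^0_y=y+s\hat k^\perp\cos(k\cdot y)$. Under the assumptions of Theorem 2.2 on $n$, $\varepsilon$ and $\Psi$, for $0\le t\le T/n$,*

$$\tilde a_y=y+s\hat k^\perp\cos(k\cdot y)\cos\big(\tfrac12\sqrt\Omega\,|k|\,t\big)+O(s^2)+O_s(h).$$

*Proof.* Put $\Theta(s)=\mathcal W(I+s\,\hat k^\perp\otimes\hat k)$. The ansatz $X=y+\phi(\tau,\hat k\cdot y)\hat k^\perp$ preserves area, and the longitudinal force is absorbed by the pressure. So (2.3) reduces to $\partial_\tau^2\phi=\Theta''(\phi')\phi''$.

Since $\log|\eta|$ is harmonic, the hyperbolic Laplacian of (2.2) in $z$ equals $\pi/2$. At the triangular point, threefold symmetry makes the gradient vanish and the Hessian isotropic. A simple shear moves $z$ at unit hyperbolic speed, so $\Theta''(0)=\pi/4$.

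For small $s$ this scalar wave equation has a smooth solution on $[0,T]$, within $O(s^2)$ of the linear one. It is admissible by Proposition 2.1. Finally, $\frac12\sqrt\pi\,\tau=\frac12\sqrt\Omega\,t$. ∎

**Remark 2.1.** These data have uniform coarse-grained vorticity, so the Euler equation predicts no motion. In fact the vortices travel a distance of order $sn$ lattice spacings.

## 3 Proofs

### 3.1 The Point Vortex Regime

The proof of Theorem 2.1 rests on an approximate solution $b_y(\tau)=X^h(\tau,y)$ and on a bound for the linearized flow around it. Both are established in Section 3.1.1 (Propositions 3.1 and 3.2). We write $\|\xi\|_\infty=\max_y|\xi_y|$.

**Proof of Theorem 2.1.** We prove the following statement, which will be used again in Section 3.2.

**(S)** *If $a$ is a Lipschitz path on $[0,T']\subset[0,T]$, with $a(0)=b(0)$ and $\|\dot a-V(a)\|_\infty\le h^{10}$ almost everywhere, then $\|a-b\|_\infty\le Ch^6$.*

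Put $\xi=a-b$. As long as $\|\xi\|_\infty\le h^5$, the points are separated by at least $ch$. By (1.2), the first two derivatives of $V$ are then bounded by $Ch^{-2}$ in the maximum norm. Proposition 3.1 gives

$$\dot\xi=V'(b)\xi+O(h^{10}+h^{-2}\|\xi\|_\infty^2)=V'(b)\xi+O(h^8).$$

Duhamel's formula and Proposition 3.2 yield $\|\xi\|_\infty\le Ch^6$. For large $n$ this improves the assumed bound, and (S) follows by continuity.

Applied to the exact solution, (S) excludes collisions and gives $\|\dot a-\dot b\|_\infty\le Ch^4$. Since $X^h-X=O(h)$ with all derivatives, (2.5) follows. ∎

#### 3.1.1 Technical Estimates

Choose $q_1>0$ such that $6q_1(1+\|\nabla X\|_\infty)\le|p|$ for all $p\in\Lambda^\circ\setminus0$. Let $\chi$ be smooth and radial, with $0\le\chi\le1$, equal to one near the origin and supported in $|q|<q_1$. Define $g$ by

$$\hat g(q)=\int g(x)e^{-iq\cdot x}dx=2\pi\,\frac{1-\chi(q)}{|q|^2}.$$

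Then $g$ is even and smooth away from zero, and it decays rapidly with all its derivatives. We have

$$G(x)=\sum_{\ell\in\Lambda}g\Big(\frac{x+\ell}h\Big)+G^>(x),\qquad\hat G^>(k)=\frac{2\pi\chi(hk)}{|k|^2}\quad(k\in\Lambda^\circ\setminus0).$$

Put $\mu_a=h^2\sum_y\delta_{a_y}$ and $D_ma_y=(a_{y+hm}-a_y)/h$. Then

$$V_y(a)=v_a(a_y)-hK_y(a)^\perp,\qquad v_a=-\frac1h\nabla^\perp G^>*\mu_a,\qquad K_y(a)=-\frac1h\sum_{m\in\Lambda\setminus0}\nabla g(D_ma_y).\tag{3.1}$$

Let $\Gamma=F\Lambda$, with $F$ near the range of $\nabla X$ and $\det F=1$. Nonzero vectors of $\Gamma^\circ$ have length at least $6q_1$. Hence $G_\Gamma=\sum_{m\in\Gamma}g(\cdot+m)$, and

$$\mathcal W(F)=\pi\sum_{m\in\Lambda\setminus0}g(Fm)+\text{const}.\tag{3.2}$$

We use (3.2) to extend $\mathcal W$ to nearby matrices. For an even, rapidly decaying $f$ put

$$D^f_\Gamma(q)=\sum_{m\in\Gamma\setminus0}(1-\cos q\cdot m)\nabla^2f(m).$$

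We call $f$ *band-limited* if $\hat f$ is real, even, smooth and supported in $|q|<3q_1$. For $q$ in the Voronoi cell of $\Gamma^\circ$, Poisson summation gives

$$D_\Gamma(q)=D_\Gamma^g(q)+2\pi\chi(q)\frac{q\otimes q}{|q|^2},\qquad D^f_\Gamma(q)=\hat f(q)\,q\otimes q\quad(f\text{ band-limited}).\tag{3.3}$$

For the first identity one compares Fourier coefficients with (2.1), using that the Hessian of $g+\log|x|$ has Fourier transform $2\pi\chi\,q\otimes q/|q|^2$.

**Lemma 3.1 (Short-Range Form of Stability).** *Define $g_M$ by $\hat g_M=2\pi(1-M^{-1})\chi/(|q|^2+M^{-2})$. Stability is an open condition. There are constants $M$, $C_1$ and $c$ such that, for all $\Gamma=\nabla X(\tau,y)\Lambda$ and all $q$ in the Voronoi cell of $\Gamma^\circ$,*

$$D_\Gamma^g(q)+C_1\,q\otimes q\ge c|q|^2,\qquad D_\Gamma^{g+g_M}(q)\ge c|q|^2 .\tag{3.4}$$

*Proof.* Fix a stable $\Gamma$. We have $|D^g_\Gamma|\le C|q|^2$. By (3.3), $D_\Gamma^g\ge c|q|^2$ in the direction $q^\perp$. Young's inequality gives the first bound.

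Choose $q_0$ so small that $\hat g_M\ge C_1$ on $|q|\le q_0$ for all large $M$. On $|q|\ge q_0$, $D^{g+g_M}_\Gamma$ converges uniformly to $D_\Gamma$ as $M\to\infty$. This gives the second bound.

The second bound persists for nearby lattices, since the coefficients $\nabla^2(g+g_M)(Fm)$ depend continuously on $F$ and decay rapidly in $m$. It is preserved when $M$ increases. It also implies both stability and the first bound. Openness follows, and uniformity follows by compactness. ∎

**Proposition 3.1 (Approximate Solution).** *There are diffeomorphisms $X^h(\tau,\cdot)$ and divergence-free fields $v^h$ with mean zero, both polynomial in $h$ with smooth coefficients, that reduce to $X$ and $v$ at $h=0$. The configuration $b_y=X^h(\tau,y)$ satisfies $b(0)=a^0$ and*

$$\|\dot b-V(b)\|_\infty\le Ch^{10},\qquad v_b=v^h+O(h^{10})\ \text{ in every }C^s .$$

*Proof.* Let $X^h$ be any polynomial family reducing to $X$, and let $\varrho$ be the push-forward of Lebesgue measure under $X^h$.

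*Long-range part.* By Poisson summation,

$$\hat\mu_b(k)-\hat\varrho(k)=\sum_{p\in\Lambda^\circ\setminus0}\int_{\mathbb T}e^{i(p\cdot y/h-k\cdot X^h(y))}dy=O(h^\infty)\qquad\text{for }|k|\le3q_1/h,\tag{3.5}$$

because the gradient of the phase is at least $|p|/2h$ in modulus. Since $\varrho$ is uniformly smooth, it follows that

$$v_b=-h^{-1}\nabla^\perp G*\varrho+O(h^\infty)\quad\text{in every }C^s.\tag{3.6}$$

*Short-range part.* We have $K_y(b)=\mathcal K_h[X^h](y)$, where

$$\mathcal K_h[X](y)=-\frac1h\sum_{m\ne0}\nabla g\Big(\int_0^1\nabla X(y+shm)m\,ds\Big).$$

The argument of $\nabla g$ has length at least $c|m|$. The sum is therefore smooth in $(h,y)$, and it vanishes at $h=0$ because $\nabla g$ is odd. So $\mathcal K_h$ is smooth up to $h=0$, and by (3.2)

$$2\pi\mathcal K_0[X]=-\pi\sum_{m\neq0}\nabla^2g(\nabla X\,m)\,\nabla^2X(m,m)=-\operatorname{div}_y\partial_F\mathcal W(\nabla X).$$

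*A system without singular terms.* Let $\mathbb P$ be the projection onto divergence-free fields with mean zero, and put $\mathsf k=\mathcal K_h[X^h]\circ(X^h)^{-1}$. Consider

$$\partial_\tau X^h=(v^h-h\mathsf k^\perp)\circ X^h,\qquad\partial_\tau v^h+\mathbb P\big(v^h\cdot\nabla v^h+2\pi\varrho\,\mathsf k\big)=0.\tag{3.7}$$

At $h=0$ this is (2.3). We solve it up to errors $O(h^{11})$ by polynomials of degree ten in $h$.

The initial value of $X^h$ is the right side of (2.4). It gives $2\pi(\varrho-1)=h\operatorname{curl}v+O(h^2)$ at $\tau=0$. Hence $-h^{-1}\nabla^\perp G*\varrho$ is smooth in $h$ at $\tau=0$, and equals $v(0)$ at $h=0$. We take its Taylor polynomial as the initial value of $v^h$.

Let $z\circ X$ and $u$ be the coefficients of a given positive power of $h$ in $X^h$ and $v^h$. They must solve the linearization of the system at $h=0$:

$$\begin{aligned}\partial_\tau z+v\cdot\nabla z-z\cdot\nabla v&=u+s_1,\\ \partial_\tau u+\mathbb P(v\cdot\nabla u+u\cdot\nabla v)&=\mathbb P\big(\operatorname{div}(\mathcal A\nabla z)+\mathcal Bz+s_2\big).\end{aligned}$$

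The sources $s_1,s_2$ are smooth and determined by the previous orders. The operator $\mathcal B$ is of first order. The tensor $\mathcal A$ is symmetric, with symbol $2\pi\lim_{s\to0}s^{-2}D^g_\Gamma(sq)$.

Since $\mathbb P$ annihilates gradients, we may add $2\pi C_1\nabla\operatorname{div}z$ to the elastic term. By (3.4), $\mathcal A$ then becomes strongly elliptic. Gårding's inequality shows that

$$\sum_{|\beta|\le s}\int|\partial^\beta u|^2+\mathcal A\nabla\partial^\beta z\cdot\nabla\partial^\beta z+C|\partial^\beta z|^2$$

is equivalent to $\|u\|_{H^s}^2+\|z\|^2_{H^{s+1}}$. In its time derivative the top-order coupling terms cancel, and the transport terms are integrated by parts. This gives a Gronwall estimate for every $s$. Friedrichs regularization then yields a smooth solution on $[0,T]$.

*The constraint.* Up to errors $O(h^{11})$, (3.7) implies

$$(\partial_\tau+v^h\cdot\nabla)\varrho=-h\operatorname{curl}(\varrho\mathsf k),\qquad(\partial_\tau+v^h\cdot\nabla)\operatorname{curl}v^h=-2\pi\operatorname{curl}(\varrho\mathsf k).$$

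So $2\pi(\varrho-1)-h\operatorname{curl}v^h$ remains $O(h^{11})$ in every $C^s$. By (3.6), $v_b=v^h+O(h^{10})$. Comparing (3.1) with the first equation in (3.7) completes the proof. ∎

**Proposition 3.2 (Linear Stability).** *Every periodic solution of $\dot\xi=V'(b)\xi$ satisfies $\|\xi(\tau)\|_\infty\le Ch^{-2}\|\xi(\tau')\|_\infty$ for $0\le\tau'\le\tau\le T$.*

*Proof.* Put $\langle\xi,\xi'\rangle=h^2\sum_y\xi_y\cdot\xi_y'$, with norm $\|\xi\|_0$, and let

$$\|\xi\|_1^2=\|\xi\|_0^2+\sum_{|m|=d_0}\|D_m\xi\|_0^2 .$$

Then $\|D_m\xi\|_0\le C|m|\|\xi\|_1$. With $\sigma=\operatorname{div}\big(h^2\sum_y\xi_y\delta_{b_y}\big)$, define the quadratic forms

$$\mathsf L[\xi]=2\pi\sum_{k\ne0}\frac{\chi(hk)}{|hk|^2}|\hat\sigma(k)|^2,\qquad\mathsf B_f[\xi]=\frac{h^2}2\sum_y\sum_{m\neq0}\nabla^2f(D_mb_y)(D_m\xi_y,D_m\xi_y).$$

We use the same letters for the associated symmetric operators. Differentiating (3.1) gives

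$$(V'(b)\xi)_y=(\xi_y\cdot\nabla)v_b(b_y)-h\big((\mathsf L+\mathsf B_g)\xi\big)_y^\perp .\tag{3.8}$$

Rapid decay of $f$, and Schur's test for the separated points $b_y$, give

$$|\langle\xi',\mathsf B_f\xi\rangle|\le C\|\xi\|_1\|\xi'\|_1,\qquad0\le\mathsf L[\xi]\le Ch^{-2}\|\xi\|_0^2.\tag{3.9}$$

If $f$ is band-limited, then

$$\sum_k\hat f(hk)|\hat\sigma(k)|^2=\mathsf B_f[\xi]+O(\|\xi\|_0^2).\tag{3.10}$$

To see this, expand the differences in $\mathsf B_f$. The cross terms give the left side. The remaining terms involve the matrix field with Fourier coefficients $-\hat f(hk)\,k\otimes k\,\hat\mu_b(k)$, which is bounded by (3.5).

*Coercivity.* By (3.10),

$$\mathsf L+\mathsf B_g\ge M^{-1}\mathsf L+\mathsf B_{g+g_M}-C\|\cdot\|_0^2 .$$

Take a smooth partition of unity $\sum_i\beta_i^2=1$ with small supports, independent of $h$. For $f=g+g_M$ we have

$$\mathsf B_f[\xi]=\sum_i\mathsf B_f[\beta_i\xi]+O(\|\xi\|_0\|\xi\|_1).$$

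In $\mathsf B_f[\beta_i\xi]$ replace $D_mb_y$ by $F_im$, where $F_i$ is a value of $\nabla X$ on the support of $\beta_i$. The error is an arbitrarily small multiple of $\|\beta_i\xi\|_1^2$ if the supports and $h$ are small. The resulting form is diagonal in Fourier variables, with symbol $h^{-2}D^f_{F_i\Lambda}$. By (3.4), for a large constant $C_0$,

$$\mathcal Q:=\mathsf L[\xi]+\mathsf B_g[\xi]+C_0\|\xi\|_0^2\ \ge\ c\big(\mathsf L[\xi]+\|\xi\|_1^2\big).\tag{3.11}$$

*Growth.* We claim that $\dot{\mathcal Q}\le C\mathcal Q$. The last term of (3.8) is orthogonal to $(\mathsf L+\mathsf B_g)\xi$, so it contributes only to the derivative of $C_0\|\xi\|_0^2$. By (3.9) and Schwarz's inequality, that contribution is at most

$$C\mathsf L[\xi]^{1/2}\|\xi\|_0+Ch\|\xi\|_1^2 .$$

We have $\dot b_y=U(b_y)$, where $U=\partial_\tau X^h\circ(X^h)^{-1}$ is uniformly smooth and $U-v_b=O(h)$ in $C^1$. All the remaining contributions from $\mathsf B_g$ and $\|\xi\|_0^2$ are thus $O(\|\xi\|_1^2)$. In the contribution from $\mathsf L$ we replace $\nabla v_b$ by $\nabla U$. By (3.9) this costs $C\mathsf L[\xi]^{1/2}\|\xi\|_0$.

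What is left is the derivative of $\mathsf L[\xi]$ when $\dot b=U(b)$ and $\dot\xi=(\xi\cdot\nabla)U(b)$. For this motion $\partial_\tau\sigma+\operatorname{div}(U\sigma)=0$. After symmetrization the derivative equals

$$-\frac i{h^2}\sum_{k,l\neq0}\big(k\hat G^>(k)-l\hat G^>(l)\big)\cdot\hat U(k-l)\,\overline{\hat\sigma(k)}\,\hat\sigma(l).$$

The difference in parentheses is bounded by $C|k-l|/(|k||l|)$. It vanishes unless $\min(|k|,|l|)\le q_1/h$.

Since $|\hat\sigma(k)|\le|k|\|\xi\|_0$ and $\hat U$ decays rapidly, the terms with $\max(|k|,|l|)>2q_1/h$ sum to $O(\|\xi\|_0^2)$. The others are bounded by

$$C\sum_{0<|k|\le2q_1/h}\frac{|\hat\sigma(k)|^2}{|hk|^2}\le C\mathsf L[\xi]+C\sum_k\hat f(hk)|\hat\sigma(k)|^2,$$

where $f$ is band-limited, $\hat f\ge0$, and $\hat f=1$ on $|q|\le2q_1$. By (3.9)–(3.11) this is at most $C\mathcal Q$, which proves the claim.

Finally, $ch^2\|\xi\|_\infty^2\le\mathcal Q\le Ch^{-2}\|\xi\|_\infty^2$, and Gronwall's inequality gives the result. ∎

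### 3.2 The Regime $1\ll N\le\varepsilon^{-\alpha}$

Here $\mathcal O(x)$ denotes a quantity bounded by $C(N|\log\varepsilon|)^{C'}x$, where the exponent $C'$ is absolute. Only finitely many exponents occur. We fix $\alpha$ so small that these prefactors are absorbed by each gain in powers of $\varepsilon$ used below, and that $\mathcal O(\varepsilon^{1/80})\le h^{10}$.

We measure the distance between a wave function and a configuration by

$$\mathrm d(\Psi,a)=\sup_{\operatorname{Lip}\varphi\le1}\Big|\int_{\mathbb T}\varphi\,\omega-2\pi\sum_y\varphi(a_y)\Big|\ \le\ \|j-w_a\|_{L^1}.$$

The energy outside the cores is compared with that of $w_a$ through

$$\Sigma_r(\Psi,a)=\int_{\mathbb T_r}|\nabla|\Psi||^2+\Big|\frac j{|\Psi|}-w_a\Big|^2+\frac{(1-|\Psi|^2)^2}{2\varepsilon^2},\qquad\mathbb T_r=\mathbb T\setminus\bigcup_yB_r(a_y).$$

Two static estimates, Lemmas 3.2 and 3.3, are postponed to Section 3.2.1.

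**Proof of Theorem 2.2.** Since $E=\mathcal O(1)$, we have $\|1-|\Psi|^2\|_{L^2}=\mathcal O(\varepsilon)$ and $\|\omega\|_{L^1}=\mathcal O(1)$. The local conservation laws are

$$n\partial_\tau|\Psi|^2+\operatorname{div}j=0,\qquad n\partial_\tau j+\operatorname{div}\mathsf T+2\pi Nj^\perp+\nabla P=0,\tag{3.12}$$

where $P$ is a scalar and

$$\mathsf T=\nabla|\Psi|\otimes\nabla|\Psi|+\frac{j\otimes j}{|\Psi|^2}.$$

They show that $|\int j|$ is conserved, and hence at most $\varepsilon^{1/4}$. They also give, for smooth periodic $\varphi$,

$$\frac d{d\tau}\int\varphi\,\big(\omega-2\pi N(|\Psi|^2-1)\big)=-h\int\nabla\nabla^\perp\varphi:\mathsf T.\tag{3.13}$$

Divide $[0,T]$ into equal steps of length $\vartheta\in[\frac12\varepsilon^{1/16},\varepsilon^{1/16}]$, and put $\tau_\nu=\nu\vartheta$. Starting from $a^0$, we construct configurations $a^\nu$ such that

$$\mathrm d(\Psi(\tau_\nu),a^\nu)\le\varepsilon^{1/4},\qquad\|a^\nu-b(\tau_\nu)\|_\infty\le h^5,\qquad e_\nu:=\big(E-H_\varepsilon(a^\nu)\big)_+\le1.\tag{3.14}$$

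Suppose that this has been done up to the index $\nu$, and let $\tau\in[\tau_\nu,\tau_{\nu+1}]$.

*Locating the vortices.* By (3.13), $\int\varphi\,\omega$ changes by $\mathcal O(\vartheta)\|\varphi\|_{C^2}$ during the step. Mollifying a Lipschitz $\varphi$ on the scale $\sqrt\vartheta$, we get

$$\mathrm d(\Psi(\tau),a^\nu)=\mathcal O(\sqrt\vartheta)\le\varepsilon^{1/40}.$$

Lemma 3.3 provides a configuration $\tilde a(\tau)$ near $a^\nu$ with $\mathrm d(\Psi(\tau),\tilde a(\tau))\le\varepsilon^{1/4}$. We set $a^{\nu+1}=\tilde a(\tau_{\nu+1})$.

Testing (3.13) with coordinate functions cut off on the scale $ch$ gives $\|\tilde a(\tau)-a^\nu\|_\infty=\mathcal O(\vartheta)$. Hence $H_\varepsilon(\tilde a(\tau))=H_\varepsilon(a^\nu)+\mathcal O(\vartheta)$. Lemma 3.2 with $r=\varepsilon^{1/8}$ then yields

$$\Sigma_r(\Psi(\tau),\tilde a(\tau))\le2e_\nu+\mathcal O(\vartheta).\tag{3.15}$$

*Motion during one step.* Let $\varphi$ be affine on each disc $B_{ch}(a_y^\nu)$, with $\|\varphi\|_{C^5}=\mathcal O(1)$. Write $w=w_{a^\nu}$ and $j/|\Psi|=w+w'$. Inserting this in $\mathsf T$ splits the right side of (3.13) into three terms.

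The first term is

$$-h\int\nabla\nabla^\perp\varphi:w\otimes w=2\pi\sum_y\nabla\varphi(a_y^\nu)\cdot V_y(a^\nu).$$

To check this, smear each vortex radially inside its disc. By Newton's theorem, $w$ does not change on the support of $\nabla^2\varphi$. Then use $\operatorname{div}(w\otimes w)=\frac12\nabla|w|^2+w^\perp\operatorname{curl}w$, the identity $\int\nabla\varphi\cdot w=0$, and the mean value property.

The second term is quadratic in $w'$ and $\nabla|\Psi|$. On the support of $\nabla^2\varphi$ we have $w-w_{\tilde a(\tau)}=\mathcal O(\vartheta)$. By (3.15), the term is bounded by $Ch\|\nabla^2\varphi\|_\infty e_\nu+\mathcal O(\vartheta)$.

The third term has the form $\int Y\cdot w'$, where $Y$ is independent of time and $\|Y\|_{C^3}=\mathcal O(1)$. It equals $\int Y\cdot(j-w)+\mathcal O(\varepsilon)$. Decompose $Y=\nabla\phi_1+\nabla^\perp\phi_2+\bar Y$, with $\bar Y$ constant. By (3.12),

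$$\int Y\cdot(j-w)=n\frac d{d\tau}\int\phi_1(|\Psi|^2-1)-\Big(\int\phi_2\,\omega-2\pi\sum_y\phi_2(a_y^\nu)\Big)+\bar Y\cdot\int j .$$

The last two terms are $\mathcal O(\vartheta)$, and the time integral of the first is $\mathcal O(\varepsilon)$.

Integrating (3.13) over the step and using $\varepsilon^{1/4}\le\vartheta^2$, we obtain

$$\Big|\sum_y\nabla\varphi(a_y^\nu)\cdot\big(a_y^{\nu+1}-a_y^\nu-\vartheta V_y(a^\nu)\big)\Big|\le Ch\vartheta\|\nabla^2\varphi\|_\infty e_\nu+\mathcal O(\vartheta^2).\tag{3.16}$$

*The energy excess.* By Proposition 3.1 and (3.14), $V_y(a^\nu)=v(\tau_\nu,a^\nu_y)+O(h)$. Write $v(\tau_\nu)^\perp=\nabla\psi$ with $\psi$ periodic. Let $\beta$ be a cut-off equal to one on $B_{c}$ and supported in $B_{2c}$, with $c$ small. Choose

$$\varphi=\psi+\sum_y\beta\Big(\frac{x-a_y^\nu}h\Big)\Big[\psi(a_y^\nu)+V_y(a^\nu)^\perp\cdot(x-a_y^\nu)-\psi(x)\Big].$$

On the support of the cut-off, the bracket is $O(h^2)$ and its gradient is $O(h)$. Therefore $\|\nabla^2\varphi\|_\infty\le C$, *uniformly in $N$*.

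By (1.2) and (1.3), $\nabla_{a_y}H_\varepsilon=2\pi h^{-1}V_y^\perp$. Taylor's formula, the identity $V_y^\perp\cdot V_y=0$ and (3.16) give

$$e_{\nu+1}\le(1+C\vartheta)e_\nu+\mathcal O(\vartheta^2).$$

Since $e_0\le\varepsilon^{1/4}$, we conclude that $e_{\nu'}=\mathcal O(\vartheta)$ for all $\nu'\le\nu+1$.

*Closing the induction.* Now use (3.16) with cut-off coordinate functions. In every step so far,

$$a^{\nu'+1}-a^{\nu'}=\vartheta V(a^{\nu'})+\mathcal O(\vartheta^2).$$

The piecewise linear interpolant thus solves $\dot a=V(a)$ up to an error $\mathcal O(\vartheta)\le h^{10}$. By (S) it stays within $Ch^6$ of $b$. This proves (3.14) at the index $\nu+1$.

It follows that $\tilde a$ is within $Ch^6$ of $b$, and hence of $a$, on all of $[0,T]$. From (3.15),

$$\|j-w_{\tilde a}\|_{L^1}=\mathcal O(\sqrt\vartheta)\le\varepsilon^{1/40}.$$

Against a smooth field $Y$, we may therefore replace $hj$ by $hw_b=-h^{-1}\nabla^\perp G*\mu_b$, with error $O(h^5)$. By (3.5), (3.6) and Proposition 3.1, we may then replace it by $v^h=v+O(h)$.

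*Existence of data.* We use the periodic version of the trial state of [5]. Let $\nabla\theta=w_{a^0}+A$. Then $e^{i\theta}$ is single-valued, and it determines the phases $c_\ell$. Take $r=\sqrt\varepsilon$. In each disc $B_r(a_y^0)$ multiply $e^{i\theta}$ by $u_r(x-a_y^0)e^{-i\arg(x-a_y^0)}$, where $u_r$ is the minimizer in (F1) below. By (F1) and (3.18), both errors in (2.6) are $\mathcal O(r)$. A small mollification gives data in $H^2$. ∎

#### 3.2.1 Technical Estimates

Let $\mathsf e_\varepsilon(u)=\frac12|\nabla u|^2+(1-|u|^2)^2/4\varepsilon^2$ and $Ju=\det\nabla u$. For a disc $B$, let $\|\cdot\|_B$ be the norm dual to the $1$-Lipschitz functions vanishing on $\partial B$. We use two published results.

**(F1)** ([24, Theorem 1.3 and Lemma 6.8]; see also [11].) If $2\varepsilon\le r$, $u\in H^1(B_r)$ and $s=\|Ju-\pi\delta_0\|_{B_r}\le r/4$, then

$$\int_{B_r}\mathsf e_\varepsilon(u)\ge\pi\log\frac r\varepsilon+\gamma-\frac Cr\Big(s+\varepsilon\sqrt{\log(r/\varepsilon)}\Big).$$

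The minimizer $u_r$ with boundary values $x/|x|$ has energy $\pi\log(r/\varepsilon)+\gamma+O(\varepsilon^2/r^2)$.

**(F2)** ([25, Theorems 4.1 and 6.1], with balls of total radius $\varepsilon^{2/5}$.) If $\varepsilon$ is small and $\int_{B_1}\mathsf e_\varepsilon(u)\le4|\log\varepsilon|$, then there are points $x_i$ and integers $d_i$ such that

$$\Big\|Ju-\pi\sum_id_i\delta_{x_i}\Big\|_{B_1}\le\varepsilon^{1/3},\qquad\int_{B_1}\mathsf e_\varepsilon(u)\ge\pi\sum_i|d_i|\,\big(\tfrac35|\log\varepsilon|-C\big).$$

In a disc with centre $x_0$ we use the local gauge $u=e^{-i\Omega x_0^\perp\cdot x}\Psi$. The vector potential becomes $A_0=\Omega(x-x_0)^\perp$, and

$$\omega=2Ju+\operatorname{curl}\big((1-|u|^2)A_0\big).$$

So $\omega$ and $2Ju$ differ by $\mathcal O(\varepsilon)$ in the dual norm. If the points $a_y$ are separated by $ch$ and $a_y$ is the one nearest to $x$, then

$$\Big|w_a(x)-\frac{(x-a_y)^\perp}{|x-a_y|^2}\Big|\le CN .\tag{3.17}$$

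**Lemma 3.2 (Splitting of the Energy).** *Let the points of $a$ be separated by $ch$. Assume $E(\Psi)\le H_\varepsilon(a)+2$ and $\mathrm d(\Psi,a)\le r^2$, with $\varepsilon^{1/8}\le r\le\varepsilon^{1/80}$. Then*

$$E(\Psi)-H_\varepsilon(a)=\tfrac12\Sigma_r(\Psi,a)+\sum_yE_y+\mathcal O(r),$$

*where $E_y$ is the energy of $\Psi$ in $B_r(a_y)$ minus $\pi\log(r/\varepsilon)+\gamma$. Moreover $E_y\ge-\mathcal O(r)$.*

*Proof.* The local gauge changes the energy in $B_r(a_y)$ by $\mathcal O(r)$, so the last claim follows from (F1).

Truncate the electrostatic potential by setting

$$\psi_r=\sum_y\Big[G(\cdot-a_y)+\min\Big(0,\log\frac{|\cdot-a_y|}r\Big)\Big].$$

Then $w_a=-\nabla^\perp\psi_r$ on $\mathbb T_r$. The gradient of $\psi_r$ is $\mathcal O(1/r)$ everywhere, and $\mathcal O(1)$ in the discs. Both $|j|$ and $|w_a|$ have integral $\mathcal O(r)$ over the discs. Integration by parts gives

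$$\frac12\int_{\mathbb T_r}|w_a|^2=\pi\sum_y\psi_r(a_y)+\mathcal O(r)=H_\varepsilon(a)-N\Big(\pi\log\frac r\varepsilon+\gamma\Big)+\mathcal O(r),\tag{3.18}$$

and

$$\int_{\mathbb T_r}(j-w_a)\cdot w_a=\int\psi_r\,\omega-2\pi\sum_y\psi_r(a_y)+\mathcal O(r)=\mathcal O(r).$$

Replacing $j$ by $j/|\Psi|$ in the last integral costs $\mathcal O(\varepsilon/r)$. The identity now follows from $|(\nabla-iA)\Psi|^2=|\nabla|\Psi||^2+|j|^2/|\Psi|^2$, by expanding the square around $w_a$. ∎

**Lemma 3.3 (Localization of the Vortices).** *Under the assumptions of Lemma 3.2 with $r=\varepsilon^{1/80}$, there is a configuration $a'$ such that $\|a'-a\|_\infty\le Cr^2$ and $\mathrm d(\Psi,a')\le\varepsilon^{1/4}$.*

*Proof.* By Lemma 3.2, $\Sigma_r\le C$ and $E_y\le C$. Cover $\mathbb T$ by the discs $B_{1/N}(a_y)$, together with $\mathcal O(1)$ discs of radius $1/(4N)$ whose centres are at distance at least $1/(2N)$ from all vortices. The cover can be chosen to carry a partition of unity with gradients $O(N)$.

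In all these discs $|A_0|\le\pi$. By (3.17), the integral of $\mathsf e_\varepsilon(u)$ is at most $\pi|\log\varepsilon|+C\sqrt{|\log\varepsilon|}$ on a disc of the first kind, and at most $C$ on a disc of the second kind.

Rescale each disc to radius one and apply (F2). Since $2\cdot\frac35>1$ and $\alpha$ is small, $\sum|d_i|\le1$ in the first case and $\sum|d_i|=0$ in the second. In the first case, test with $(1/N-|x-a_y|)_+$ and use $\mathrm d(\Psi,a)\le r^2\ll1/N$. This shows that there is exactly one point $a'_y$, that its degree is $+1$, and that $|a_y'-a_y|\le Cr^2$.

Summing with the partition of unity gives $\mathrm d(\Psi,a')=\mathcal O(\varepsilon^{1/3})\le\varepsilon^{1/4}$. ∎

## 4 Conclusions and Perspectives

Over times of the order of $\sqrt N$ rotation periods, the vortex lattice of a rotating condensate behaves as an incompressible elastic solid. Its stored energy is the electrostatic energy of the strained lattice. This justifies Tkachenko's waves and the elastic stress of Baym and Chandler within GP theory, and it identifies their nonlinear form.

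The result has definite limits. The exponent $\alpha$ is small and has not been optimized, whereas we expect the limit to hold for $N\ll1/\varepsilon$. The data must be well prepared in the strong sense (2.6), which excludes lattice defects. The geometry is periodic, so the boundary effects of a real trap are not treated. Finally, the theorems stop when the elastic solution ceases to be smooth or the strained lattice loses stability. Describing the motion beyond that time, where dislocations should appear, is an open problem.
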